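# On the systole of the two-sphere: the range of minimality of the round metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the area of a quarter-pinched Riemannian two-sphere is at least $1/\pi$ times the square of its systole, with equality only for Zoll metrics. This was known for pinching greater than $0.8307\ldots$. Our proof needs only that the curvature be at least $1$ and the injectivity radius at least $\pi/2$. In the opposite direction, the inequality fails for smooth metrics arbitrarily close to the round one in $C^{1,\nu}$, for every $\nu<1$. The local minimality of the round metric, known in the $C^2$ topology, is therefore sharp in the Hölder scale.

## 1. Introduction

Let $g$ be a smooth Riemannian metric on $S^2$, with area $\mathcal A(S^2,g)$ and Gaussian curvature $K$. Its *systole* $\mathrm{sys}(S^2,g)$ is the least length of a nonconstant closed geodesic, and its *systolic area* is
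$$\mathfrak S(S^2,g)=\frac{\mathcal A(S^2,g)}{\mathrm{sys}(S^2,g)^2}.$$
C. Croke [Cr] proved that $\mathfrak S$ has a positive lower bound, and R. Rotman [Ro] obtained the bound $1/32$. The infimum is conjectured to be $1/(2\sqrt3)$, the value for the doubled equilateral triangle of Calabi and Croke. The round metric $g_0$ has systolic area $1/\pi$. So does every *Zoll metric*, that is, every metric whose geodesics are all closed with the same length [We].

F. Balacheff [Ba] showed that every conformal direction at $g_0$ is tangent to a variation along which $\mathfrak S\ge 1/\pi$, and conjectured that $g_0$ is a local minimum. After further evidence in [APB], the conjecture was proved in the $C^2$ topology by A. Abbondandolo, B. Bramham, U. Hryniewicz and P. Salomão [ABHS1]. They obtained $\mathfrak S\ge1/\pi$ when $K>0$ and
$$\frac{\min K}{\max K}>\frac{4+\sqrt7}{8}=0.8307\ldots$$
They later proved the same inequality near every Zoll metric [ABHS2] and for spheres of revolution [ABHS3]. To our knowledge this pinching constant has not been improved, and local minimality in coarser topologies has remained undecided. We address both questions.

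**Theorem A.** *Suppose that $K\ge1$ and that the injectivity radius of $g$ is at least $\pi/2$. Then*
$$\mathfrak S(S^2,g)\ge\frac1\pi,$$
*with equality if and only if $g$ is Zoll.*

When $K>0$, the injectivity radius of $(S^2,g)$ is at least $\pi/\sqrt{\max K}$ [Kl]. After rescaling, we obtain:

**Corollary.** *The conclusion of Theorem A holds whenever $K>0$ and $\min K\ge\frac14\max K$.*

The Calabi–Croke sphere is a local minimum of $\mathfrak S$ even in the Lipschitz topology [Sa]. The round sphere is not.

**Theorem B.** *For every $\nu\in(0,1)$ there are smooth functions $f_n$, tending to $0$ in $C^{1,\nu}(S^2)$, such that the metrics $g_n=(1+f_n)^2g_0$ satisfy*
$$\mathrm{sys}(S^2,g_n)>2\pi,\qquad \mathcal A(S^2,g_n)<4\pi .$$
*In particular, $g_0$ is not a local minimum of $\mathfrak S$ in the $C^0$, $C^1$ or $C^{1,\nu}$ topology, even within its conformal class.*

Section 2 derives Theorem A from a statement about pairs of annulus maps, and then proves that statement. Section 3, which is independent and has its own notation, proves Theorem B. The last section lists what remains open.

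## 2. Systolic area and tilt of the Birkhoff maps

Fix $L>0$. On the strip $\Sigma=\mathbb R\times[0,\pi]$ we use coordinates $(x,\alpha)$, and we put $p=\cos\alpha$ and $R(x,\alpha)=(x,\pi-\alpha)$. Integrals over $\Sigma$ are taken over one period $0\le x\le L$ with respect to $dx\,dp$. The total mass is $2L$.

Let $\Phi=(X,\beta)$ be a diffeomorphism of $\Sigma$ that commutes with translation by $L$ and preserves each boundary line, and put $P=\cos\beta$. We call $\Phi$ *admissible* if it has the following two properties.

- There is a periodic function $\sigma$, the *action*, with
$$d\sigma=P\,dX-p\,dx\ \text{ on }\Sigma,\qquad \sigma=p\,(X-x)\ \text{ on }\partial\Sigma. \tag{2.1}$$
- There is a continuous function $\theta$, the *tilt*, such that $\partial_\alpha\Phi$ is a positive multiple of $(-\sin\theta,\cos\theta)$, and $|\theta|<\pi/2$ on $\partial\Sigma$.

**Proposition.** *Let $\Phi_+$ and $\Phi_-$ be admissible maps with tilts at least $-\pi/2$. If $I=\int_\Sigma(\sigma_++\sigma_-)$ is negative, then there is a point $z$ with*
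$$\Phi_-(Rz)=R\,\Phi_+(z),\qquad \sigma_+(z)+\sigma_-(Rz)\le\frac I{4L}.$$

The use of Birkhoff maps and their action comes from [ABHS1], where the full return map is required to satisfy $|\theta|<\pi/2$. Here we treat the two hemispheres separately and impose no upper bound on $\theta$. The folds that this allows are handled by adapting S. Ivanov's argument on filling minimality of discs [Iv].

### 2.1. Background, and proof of Theorem A

**Chords.** Let $\gamma$ be a shortest closed geodesic, parametrized by arc length, and let $L$ be its length. Since $K>0$, it is simple [CC] and bounds two discs $D_\pm$. Let $D$ be one of them.

The *chord* with data $(x,\alpha)$ is the geodesic entering $D$ at $\gamma(x)$ at an angle $\alpha$ with $\dot\gamma$, followed until it leaves $D$. Denote its length by $\ell$, its exit point by $\gamma(X+L/2)$, and its angle with $\dot\gamma$ there by $\beta\in(0,\pi)$.

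We use Birkhoff's theorem and its boundary version [ABHS1, §2.1]. For $K>0$, every geodesic other than $\gamma$ is a succession of chords. The function $\ell$ extends smoothly to $\Sigma$, and $\Phi=(X,\beta)$ extends to a diffeomorphism of $\Sigma$. On $\partial\Sigma$, the chord is the arc of $\pm\gamma$ ending at the first conjugate point. We choose the lift $X$ so that $X+L/2=x+\ell$ when $\alpha=0$.

**The action.** We claim that $\sigma=\ell-L/2$ satisfies (2.1). The first identity is the first variation formula, and the second is clear for $\alpha=0$.

For $\alpha=\pi$, orient $D$ so that $\gamma$ is its oriented boundary, and choose an orthonormal frame on $D$ in which $\dot\gamma(x)$ has angle $2\pi x/L$. Follow continuously the angle of the velocity of a chord, starting from $2\pi x/L+\alpha$. Its final value is $2\pi(X+L/2)/L-\beta$: this holds modulo $2\pi$ everywhere, and exactly for $\alpha=0$. For $\alpha=\pi$ the final value is also $2\pi(x-\ell)/L+\pi$. Hence $X-x=-\sigma$, as required.

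Santaló's formula gives $\int_\Sigma\ell=2\pi\,\mathrm{area}(D)$. For the maps $\Phi_\pm$ of the two discs we therefore have
$$I=2\big(\pi\mathcal A(S^2,g)-L^2\big). \tag{2.2}$$

**The tilt.** Every chord has length at least $\pi/2$. Otherwise the minimum of $\ell$ would be attained by an interior chord without conjugate points. Near this chord, $(x,X)$ are coordinates on $\Sigma$, and the first variation shows that the chord is orthogonal to $\gamma$ at both ends. Move both ends at unit speed towards the same side of the chord. The second derivative of $\ell$ is the index form of the Jacobi field with both end values $1$. By the index lemma it is at most $-\int K<0$, a contradiction.

Along a chord, let $J''+KJ=0$ with $J(0)=0$ and $J'(0)=1$. Write $(J,J')=r(\sin\vartheta,\cos\vartheta)$ with $\vartheta(0)=0$. Then
$$\sin\beta\;\partial_\alpha X=J(\ell),\qquad \partial_\alpha\beta=-J'(\ell),$$
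and $\vartheta(\ell)=\pi$ on $\partial\Sigma$. So $\Phi$ is admissible, and in the interior $\theta$ lies in the same quadrant as $\vartheta(\ell)-\pi$. Since
$$\vartheta'=\cos^2\vartheta+K\sin^2\vartheta\ge1,$$
we get $\theta\ge-\pi/2$, with equality only where $\ell=\pi/2$.

Equality cannot hold on an open set. There we would have $0=\partial_\alpha\ell=P\,\partial_\alpha X$ and $\partial_\alpha X\ne0$, so the diffeomorphism $\Phi$ would satisfy $P\equiv0$.

**Proof of Theorem A.** Suppose that $\Phi_-(Rz)=R\Phi_+(z)$. If $z\in\partial\Sigma$, then $\sigma_+(z)+\sigma_-(Rz)=0$ by (2.1). Otherwise the chord $z$ of $D_+$ and the reversed chord $Rz$ of $D_-$ form a closed geodesic of length $L+\sigma_+(z)+\sigma_-(Rz)$. In both cases
$$\sigma_+(z)+\sigma_-(Rz)\ge0. \tag{2.3}$$
The Proposition then gives $I\ge0$, which by (2.2) is the desired inequality.

Now suppose that $I=0$ and $\Phi_-R\ne R\Phi_+$. Choose a closed interior disc on which these two maps differ everywhere and on which $\theta_+>-\pi/2$. Precompose $\Phi_+$ with a $C^1$-small Hamiltonian diffeomorphism, supported in this disc, whose action has negative integral. The tilt condition persists, the solutions of $\Phi_-(Rz)=R\Phi_+(z)$ and their actions are unchanged, and $I$ becomes negative. This contradicts the Proposition and (2.3).

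Hence $\Phi_-R=R\Phi_+$. By (2.1), the function $\sigma_++\sigma_-\circ R$ has zero differential and vanishes on the boundary. So every geodesic closes after length $L$. As $L$ is the systole, $g$ is Zoll. The converse is Weinstein's theorem [We]. ∎

### 2.2. A convex Hamiltonian

Call a map *regular* if it is a diffeomorphism of $S=\mathbb R\times[-1,1]$ in the coordinates $(x,p)$, is admissible, and has tilt greater than $-\pi/2$. We prove the Proposition first for regular maps, and remove this assumption at the end of §2.4.

For regular maps we measure the tilt in the coordinates $(x,p)$, so that $\partial_p\Phi$ is a positive multiple of $(\sin\theta,\cos\theta)$. Changing coordinates in this way preserves the quadrant of $\theta$.

The next lemma extends Moser's interpolation of twist maps [Mo]. Its proof uses the deformation of line fields introduced by Smale [Sm].

**Lemma 1.** *Let $\Phi$ be regular and let $M$ be large. There is a smooth Hamiltonian $H(t,y,\eta)$, $t\in[0,1]$, which is $L$-periodic in $y$, with $H_{\eta\eta}>0$ everywhere and $H_{\eta\eta}=1$ for large $|\eta|$, and whose flow $\psi_t$ has the following properties:*

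1. *$\psi_t(S)=\{-1\le\eta\le\eta^+(t,y)\}$ for a smooth function $\eta^+$;*
2. *$\psi_1(x,p)=(X+MP,\,P)$ on $S$;*
3. *the orbit of a point of $S$ has action $\int_0^1(\eta H_\eta-H)\,dt=\sigma+MP^2/2$.*

*Proof.* Regard $\theta$ as a function of the image point $(X,P)$. Take $M$ so large that $-\arctan M<\min\theta$, and put
$$\theta_t=(1-t)\theta-t\arctan M,\qquad v_t=(\sin\theta_t,\cos\theta_t).$$
Then $\partial_t\theta_t<0$ and $-\pi/2<\theta_t\le\theta$. The field $v_t$ points into $S$ along the lower boundary and out of $S$ along the upper one.

We show that $v_t$ has no closed orbit $\Gamma$ in the annulus $S/L\mathbb Z$. Such an orbit would be essential, because $v_t$ has no zeros. Consider embedded arcs from the lower boundary to $\Gamma$, transverse to both and otherwise disjoint from them. Along such an arc, follow continuously the clockwise angle from its tangent to $v_t$, starting in $(-\pi,\pi)$. The final value is never a multiple of $\pi$, and all these arcs are isotopic. So the sign of the final value does not depend on the arc.

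For the vertical segment ending at a lowest point of $\Gamma$, the final value is $\theta_t$. It exceeds $-\pi/2$ and is congruent to $\pi/2$ modulo $\pi$, so it is positive. For the image under $\Phi$ of the vertical segment ending at a lowest point of $\Phi^{-1}(\Gamma)$, the final value is $\theta_t-\theta\le0$. This is a contradiction.

By the Poincaré–Bendixson theorem, every orbit of $v_t$ runs from the lower boundary to the upper one. We may therefore choose first integrals $y_t$ of $v_t$, smooth in $t$ and commuting with translation by $L$, which restrict to increasing diffeomorphisms of the lower boundary. Relabelling the orbits, we arrange that $y_0=x\circ\Phi^{-1}$ and $y_1=X+MP$.

Define $\eta_t$ by $d\eta_t\wedge dy_t=dP\wedge dX$ and $\eta_t=-1$ on the lower boundary. Then $\psi_t=(y_t,\eta_t)\circ\Phi$ is an isotopy of area-preserving embeddings. It starts at the identity and satisfies (1) and (2). It is generated by a Hamiltonian $H$ on $\psi_t(S)$, which is periodic because the line $\eta=-1$ is invariant. The two sides of (3) have the same differential, so (3) holds after adding a constant to $H$.

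Put $v_t^\perp=(\cos\theta_t,-\sin\theta_t)$. Differentiating $dy_t(v_t)=0$ in $t$ gives
$$d(\partial_ty_t)(v_t)=-(\partial_t\theta_t)\,dy_t(v_t^\perp)>0 .$$
Since $\partial_ty_t=H_\eta$ and $v_t$ is a positive multiple of $\partial_\eta$, this says that $H_{\eta\eta}>0$. Finally, extend $H_{\eta\eta}$ to a positive periodic function equal to $1$ for large $|\eta|$, and integrate twice from $\eta=-1$. ∎

### 2.3. A lower bound for the total action

Let $\mathcal L$ be the Lagrangian of $H$, and define
$$f(t,x,y)=\min\Big\{|c(0)-x|+\int_0^t\mathcal L(s,c,\dot c)\,ds\ :\ c(t)=y\Big\}.$$
We use the following standard facts about Tonelli Lagrangians [CS, Chapter 6].

- Minimizers exist and are orbits of $H$. Their initial momentum lies in $[-1,1]$, and equals $\pm1$ if $\pm(c(0)-x)>0$.
- The function $f$ is Lipschitz. For each $x$ it satisfies $f_t+H(t,y,f_y)=0$ almost everywhere.
- Wherever $f_y$ exists, it is the final momentum of every minimizer.

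In particular, when $|y-x|$ is large, the minimizer starts on $\partial S$. There $f$ equals $\mp x$ plus a function of $(t,y)$, and $f_y$ equals $\eta^+$ or $-1$, according to the sign of $y-x$.

**Lemma 2.** *Write $f(x,y)=f(1,x,y)$. The distribution $\mu=-\partial_x\partial_yf$ is a nonnegative measure, of mass $2L$ over $0\le x<L$. Integrating over this period, we have*
$$\int_S\sigma+\frac{ML}3\ \ge\ \int f\,d\mu .$$

*Proof.* For $x<x'$ and $y<y'$ we have
$$f(t,x,y)+f(t,x',y')\le f(t,x,y')+f(t,x',y).$$
Indeed, take minimizers $c$ and $c'$ for the two terms on the right. If $c(0)<c'(0)$, the curves cross, and we exchange their final parts. Otherwise we exchange the sources $x$ and $x'$, which does not increase the initial cost. So $f_y$ is nonincreasing in $x$, and $\mu\ge0$. At $t=1$ the function $f_y$ goes from $-1$ to $1$ as $y-x$ goes from $-\infty$ to $+\infty$, which gives the mass.

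Fix $n$ and put $f_i=f(\cdot,iL/n,\cdot)$, $\eta_i=\partial_yf_i$ and $H_i=H(t,y,\eta_i)$. Set
$$N(t)=\sum_{i=0}^{n-1}\int_{\mathbb R}\frac{f_i+f_{i+1}}2\,(\eta_i-\eta_{i+1})\,dy .$$
Then $N(0)=L^2/n$, and $N(1)\to\int f\,d\mu$ as $n\to\infty$.

The difference $f_i-f_{i+1}$ is locally constant for large $|y|$. Stokes' formula for Lipschitz functions, the Hamilton–Jacobi equation and periodicity give
$$N(1)-N(0)=\int_0^1\!\!\int_0^L\sum_{i\in\mathbb Z}\Big[\frac{\eta_i+\eta_{i+1}}2(H_i-H_{i+1})-\frac{H_i+H_{i+1}}2(\eta_i-\eta_{i+1})\Big]dy\,dt .$$
At almost every $(t,y)$, the $\eta_i$ form a monotone subdivision of $[-1,\eta^+]$. Let $\hat H$ be the piecewise affine interpolation of $H$ at these points. By convexity $\hat H\ge H$, so the sum equals
$$[\eta H]_{-1}^{\eta^+}-2\int_{-1}^{\eta^+}\hat H\,d\eta\ \le\ \int_{-1}^{\eta^+}(\eta H_\eta-H)\,d\eta .$$
The flow preserves area. By Lemma 1, the integral of the right side over $(t,y)$ is therefore $\int_S(\sigma+MP^2/2)=\int_S\sigma+ML/3$. Let $n\to\infty$. ∎

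### 2.4. Proof of the Proposition

**Rescaling.** Let $\Phi_\pm$ be regular, and fix $C\ge1$ with $|X_\pm-x|\le C$. Put $q(u)=u^2/2M$ for $|u|\le M$, and $q(u)=|u|-M/2$ otherwise. For each of the two maps, write $y=x+M\xi$ and
$$w(x,\xi)=f(x,x+M\xi)-q(M\xi).$$

A minimizer that starts at $x$ has $|\xi-P|\le C/M$. Any other minimizer has $P=\pm1$ and $\pm\xi\ge1-C/M$; by (2.1) and Lemma 1, it gives $f=\pm(y-x)-M/2$. Since $w_\xi=M(P-q'(M\xi))$ almost everywhere, it follows that
$$|w_\xi|\le C,\qquad w=0\ \text{ for }|\xi|\ge1+C/M. \tag{2.4}$$

Let $\mu_0=-\partial_x\partial_y\,q(y-x)$, which is the measure $\mathbf 1_{|\xi|\le1}\,dx\,d\xi$. We have $\int q\,d\mu_0=ML/3$, and integration by parts gives $\int q\,d(\mu-\mu_0)=\int w\,d\mu_0$. Lemma 2 becomes
$$\int_S\sigma\ge\int w\,d(\mu+\mu_0),\qquad \mu=\mu_0+\big(M^{-1}w_{\xi\xi}-w_{x\xi}\big)\,dx\,d\xi. \tag{2.5}$$

**Pairing the two maps.** Put $w=w_+$, $v(x,\xi)=w_-(x,-\xi)$ and $F=w+v$. Let $\tilde\mu_-$ be the image of $\mu_-$ under $\xi\mapsto-\xi$, so that
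$$\tilde\mu_-=\mu_0+(M^{-1}v_{\xi\xi}+v_{x\xi})\,dx\,d\xi .$$
Add the two inequalities (2.5) and integrate by parts. Using (2.4) and $\iint(v_xw_\xi-w_xv_\xi)=0$, we obtain
$$\begin{aligned}I&\ge2\int F\,d\mu_0+\iint(w_xw_\xi-v_xv_\xi)\,dx\,d\xi-O(M^{-1})\\&=\int F\,d(\mu_++\tilde\mu_-)-O(M^{-1}).\end{aligned}$$
The measure $\mu_++\tilde\mu_-$ is nonnegative and has mass $4L$. Hence
$$\min F\le \frac I{4L}+O(M^{-1}).$$

Let $(x,\xi)$ be a minimum point of $F$. Since $I<0$, (2.4) gives $|\xi|<1-C/M$ for large $M$. The minimizers for $w_+$ at $(x,\xi)$ and for $w_-$ at $(x,-\xi)$ therefore start at $x$. Let $p_\pm$ be their initial momenta, and write $\Phi_\pm(x,p_\pm)=(X_\pm,P_\pm)$. Then
$$X_\pm+MP_\pm=x\pm M\xi,\qquad\text{so}\qquad P_++P_-=O(M^{-1}).$$

Moving the endpoints of these minimizers produces smooth functions that touch $w$ and $v$ from above at $(x,\xi)$. Their differentials are
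$$(P_+-p_+)\,dx-(X_+-x)\,d\xi\qquad\text{and}\qquad(P_--p_-)\,dx+(X_--x)\,d\xi .$$
At a minimum of $F$ these add up to zero. Thus $X_+=X_-$ and $p_++p_-=O(M^{-1})$. Moreover, by Lemma 1,
$$F(x,\xi)=\sigma_++\sigma_-+\tfrac M2\big(P_+^2+P_-^2-2\xi^2\big)=\sigma_++\sigma_-+\tfrac12(x-X_+)(P_++P_-).$$
Letting $M\to\infty$ along a subsequence gives the required point $z$.

**Removing regularity.** Let $\Phi$ be admissible with $\theta\ge-\pi/2$. Precomposing with $(x,\alpha)\mapsto(x-\varepsilon\alpha,\alpha)$ gives a map $\Phi'$ with tilt greater than $-\pi/2$. The function
$$p_\varepsilon=\frac{\cos\alpha+\varepsilon(1-2\alpha/\pi)}{1+\varepsilon}$$
is a smooth coordinate on $[0,\pi]$, and $R$ changes its sign.

The form $\omega_\varepsilon=dp_\varepsilon\wedge dx$ and its pullback by $\Phi'$ have the same total area. Both converge uniformly to $dp\wedge dx$. Match first the areas of vertical bands, and then the densities along each vertical. This gives a diffeomorphism $h_\varepsilon$, sending verticals to verticals and converging uniformly to the identity, such that $\Phi'h_\varepsilon$ preserves $\omega_\varepsilon$.

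Precomposing further with a translation in $x$ of size $o(1)$, we arrange that (2.1) holds on both boundary lines. The resulting map is regular in the coordinates $(x,p_\varepsilon)$ and converges uniformly to $\Phi$. Its action also converges uniformly, since it is obtained by integrating $P\,dX$ along the images of the verticals, which are those of $\Phi'$. Apply the regular case to these approximations of $\Phi_\pm$ and pass to a limit. ∎

## 3. Systolic area and oscillating metrics

We prove Theorem B. For general Reeb flows, large systolic ratios are obtained by lowering the mean action of a return map away from its fixed points [ABHS2]; see also [Hu]. We realize this mechanism by a conformal factor that oscillates near three equally spaced points of the equator. The lengths of closed geodesics near the equator are then governed by a function of three variables.

### 3.1. The model and the metrics

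**Lemma 3.** *There are $m_0>0$ and a real $1$-periodic trigonometric polynomial $W$ of mean zero with the following property. If $S=Y_0+Y_1+Y_2$ and $W'(Y_j)=S$ for $j=0,1,2$, then*
$$\sum_jW(Y_j)-\frac{S^2}2\ge m_0 .$$

*Proof.* Let $V$ be the $1$-periodic function equal to $x^2+x^4$ on $[-\frac12,\frac12]$. Its mean is $23/240$. Put $\partial V(x)=\{2x+4x^3\}$ for $|x|<\frac12$, and $\partial V(\frac12)=[-\frac32,\frac32]$.

Suppose that $x_j\in(-\frac12,\frac12]$, that $S\in\partial V(x_j)$ for each $j$, and that $S\equiv x_0+x_1+x_2+\frac12 \pmod 1$. Let $n$ be the number of $x_j$ equal to $\frac12$. The remaining $x_j$ have a common value $x$, with $S=2x+4x^3$. Put $E=\sum V(x_j)-S^2/2$.

- If $n=0$, then $x-4x^3\in\frac12+\mathbb Z$, which is impossible.
- If $n=1$, then $4x^3\in\mathbb Z$. So $x=S=0$ and $E=5/16$.
- If $n=2$, then $|S|=|x|+\frac12$. So $E\ge\frac58+x^2-\frac12(|x|+\frac12)^2\ge\frac38$.
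- If $n=3$, then $S\in\{0,\pm1\}$. So $E\ge7/16$.

In all cases $E\ge\frac5{16}=3\cdot\frac{23}{240}+\frac1{40}$.

The Fejér means $V_N$ converge uniformly to $V$. Their kernels are positive, so whenever $x_N\to x$, the limit points of $V_N'(x_N)$ lie in $\partial V(x)$. By compactness, $W(Y)=V_N(Y-\frac16)-\frac{23}{240}$ has the required property for large $N$, with $m_0=1/80$. ∎

**The cutoff.** Let $\zeta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[1+\delta,\infty)$. If $S=\sum Y_j$ and $\zeta(r)W'(Y_j)=S$ for each $j$, then
$$\frac2{\sqrt3}\Big(\zeta(r)\sum_jW(Y_j)-\frac{S^2}2\Big)\ge m(r). \tag{3.1}$$
Here $m=m_0$ on $[0,1]$, $m=-C_1$ on $(1,1+\delta)$, and $m=0$ beyond, with $C_1$ depending only on $W$. Fix $\delta<1$ so small that $\int_0^\infty m(r)\,r\,dr>0$.

By Weierstrass' theorem there are a polynomial $Q$ and a constant $c_1>0$ such that $b(r)=(1+r^2)^{-3/2}Q\big((1+r^2)^{-1}\big)$ satisfies
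$$b(r)+m(r)\ge c_1(1+r^2)^{-3/2},\qquad\int_0^\infty b(r)\,r\,dr<0. \tag{3.2}$$
Differentiate the identity
$$\int_0^{2\pi}\frac{ds}{\tau+r^2\sin^2s}=\frac{2\pi}{\sqrt{\tau(\tau+r^2)}}$$
repeatedly in $\tau$ at $\tau=1$, and take linear combinations. This gives a function $B(y)$, polynomial in $(1+y^2)^{-1}$ without constant term, such that $\int_0^{2\pi}B(r\sin s)\,ds=b(r)$. Let $B_0$ correspond in the same way to $b_0(r)=(1+r^2)^{-3/2}$.

**The metrics.** View $(S^2,g_0)$ as the unit sphere of $\mathbb R^3$, with height function $x_3$. Let $t$ be the longitude and $y$ the tangent of the latitude. The great circles other than the meridians are the solutions of $y''+y=0$. Put $t_j=2\pi j/3$.

Fix $0<a<\min(\frac12,1-\nu)$. For small $\lambda>0$ put
$$\varepsilon=\lambda^a,\qquad\rho=\lambda^{1-a},\qquad\text{so that}\quad \rho\varepsilon=\lambda\ \text{ and }\ \lambda\ll\rho\ll\varepsilon .$$
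The constants implicit in $\lesssim$ and $O(\cdot)$ below do not depend on $\lambda$.

Write $W(Y)=\sum_{k\ne0}c_ke^{2\pi ikY}$. Define $\chi_k(\tau,q)$ by Fourier inversion from
$$\int_{\mathbb R}\chi_k(\tau,q)\,e^{2\pi ikp\tau}d\tau=\zeta\big(\sqrt{q^2+p^2}\big). \tag{3.3}$$
The function $\chi_k=\chi_{-k}$ is real, Schwartz in $\tau$, and supported in $|q|\le2$. We take $g=(1+f)^2g_0$, where $f=f_1+f_2$ and
$$f_1=\frac2{\sqrt3}\frac{\lambda^2}\varepsilon\sum_{j\in\mathbb Z}\sum_kc_k\,\chi_k\Big(\frac{t-t_j}\varepsilon,\frac y\rho\Big)e^{2\pi iky/\lambda},$$
$$f_2=\lambda^2B\Big(\frac{x_3}\rho\Big)+\lambda^2\varepsilon^{1/2}\sum_{0\le n\le\log_2(1/\rho)}4^{-n}B_0\Big(\frac{x_3}{2^n\rho}\Big).$$

With the weight $\omega=\mathbf 1_{|y|\le2\rho}\sum_j(1+|t-t_j|/\varepsilon)^{-2}$, we have
$$\begin{gathered}|f_1|\lesssim\lambda\rho\,\omega,\qquad|\nabla f_1|\lesssim\rho\,\omega,\qquad|\partial_tf_1|\lesssim\rho^2\omega,\\ |f_2|\lesssim\lambda^2,\qquad|\nabla f_2|\lesssim\lambda\varepsilon\,(1+|x_3|/\rho)^{-2}.\end{gathered} \tag{3.4}$$
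Also $|\nabla^2f|\lesssim\rho/\lambda$. By interpolation, $\|f\|_{C^{1,\nu}}\lesssim\lambda^{1-a-\nu}\to0$.

**The area.** On a great circle of maximal height $\rho r$, the integral of $f_2$ is
$$\lambda^2\Big(b(r)+\varepsilon^{1/2}\sum_n4^{-n}b_0(2^{-n}r)\Big). \tag{3.5}$$
The sum over $n$ is bounded above, and is $\gtrsim(1+r)^{-2}$. Averaging over all great circles gives
$$\int_{S^2}f_2=2\lambda^2\rho^2\Big(\int_0^\infty b(r)\,r\,dr+o(1)\Big),$$
since the sum over $n$ contributes only $O(\lambda^2\rho^2\varepsilon^{1/2}\log(1/\rho))$.

Each integration by parts in $y$ gains a factor $\varepsilon$ in $\int f_1$, so this integral is smaller than any power of $\lambda$. Finally, $\int f^2\lesssim\lambda^2\rho^3\varepsilon+\lambda^4=o(\lambda^2\rho^2)$. By (3.2), $\mathcal A(S^2,g)<4\pi$ for small $\lambda$.

### 3.2. Proof that the systole exceeds $2\pi$

Suppose that, for a sequence $\lambda\to0$, the metric $g$ has a closed geodesic $c$ of length at most $2\pi$. Parametrize it by round arc length $s$, and let $T$ be its round length. Its $g$-length is $T+\int_cf\,ds$. The unit vector $u=c\times\dot c$ satisfies
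$$\frac d{ds}\big((1+f)u\big)=c\times\nabla f. \tag{3.6}$$

Choose $s=0$ where $|x_3|$ is largest on $c$, and write this maximum as $\rho r$. Let $c_0$ be the great circle tangent to $c$ there, with pole $u_0=u(0)$. By (3.4) and (3.6), $\dot u=O(\rho)$. So $c$ is a graph going once around $c_0$. Its height over $c_0$ and its slope are $O(|u-u_0|)$, because $u$ is orthogonal to $c$ and $\dot c$. Consequently
$$T=2\pi+O\Big(\int|u-u_0|^2ds\Big). \tag{3.7}$$
We distinguish two cases, using a large constant $r_*$ fixed in the first one.

***First case: $r\ge r_*$.*** The constants in this case do not depend on $r$ or $r_*$. Note that $r\le1/\rho$.

Along $c$ we have $x_3^2+\dot x_3^2=1-u_3^2=\rho^2(r+O(1))^2$. For large $r_*$, the part of $c$ where $|x_3|\le\rho r/2$ therefore consists of boundedly many arcs, on which $|\dot x_3|\asymp\rho r$. It follows that
$$\int_c\omega\,ds\lesssim\varepsilon,\qquad\int_c(1+|x_3|/\rho)^{-2}ds\lesssim\frac1r. \tag{3.8}$$
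For the first bound, either $\rho r\le\frac12$ and $|\dot t|\ge\frac12$, or $c$ spends a time $O(\rho)$ in the band $|y|\le2\rho$. In this band the geodesic equation gives $|\ddot t|+|\ddot y|\lesssim\rho$.

Call *amplitude* a linear combination, with bounded coefficients, of functions
$$\dot t^{\,i}\Big(\frac{\rho r}{\dot y}\Big)^l\,h(t,y)\sum_j\chi\Big(\frac{t-t_j}\varepsilon,\frac y\rho\Big).$$
Here $i,l\ge0$, $h$ is smooth and periodic in $t$, and $\chi$ is Schwartz in its first variable and supported in $|q|\le2$. These data are independent of $\lambda$. Every amplitude is $O(\omega)$. We claim that, for an amplitude $A$, an integer $k\ne0$ and $0\le s\le T$,
$$\Big|\int_0^sA\,e^{2\pi iky/\lambda}ds\Big|\lesssim\frac\varepsilon r\,\omega(c(s))+\varepsilon\big(r^{-4}+\varepsilon r^{-2}\big). \tag{3.9}$$

Indeed, an integration by parts gives a boundary term $O(\varepsilon\omega/r)$, which vanishes at $s=0$. It replaces $A$ by a constant multiple of
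$$\lambda\frac d{ds}\Big(\frac A{\dot y}\Big)=\frac1rA_1+\varepsilon A_2+O(\varepsilon r^{-2}\omega).$$
The amplitudes $A_1$ and $A_2$ come from the derivatives in $t$ and in $y$. The last term contains $\ddot t$ and $\ddot y$. Repeat this $N\ge4$ times, with $N$ fixed so that $\varepsilon^N\le\varepsilon\rho^2$. The remaining integrand is $O((r^{-1}+\varepsilon)^N\omega)$, and (3.9) follows from (3.8).

Both $f_1/(\lambda\rho)$ and the components of $\rho^{-1}c\times\nabla f_1$ are finite sums of terms $Ae^{2\pi iky/\lambda}$. So (3.4), (3.6), (3.8) and (3.9) give
$$\Big|\int_cf_1\,ds\Big|\lesssim\lambda^2(r^{-4}+\varepsilon r^{-2}),\qquad|u-u_0|\lesssim\lambda\Big(\frac\omega r+r^{-4}+\frac\varepsilon r\Big).$$
By (3.7), $|T-2\pi|\lesssim\lambda^2(r^{-8}+\varepsilon r^{-2})$.

The curve $c$ stays within $O(\lambda/r)$ of $c_0$. By (3.4) and (3.8), the integrals of $f_2$ over $c$ and over $c_0$ therefore differ by $O(\lambda^2\varepsilon r^{-2})$. Using (3.2) and (3.5), we find constants $c_2,C_2>0$ such that
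$$\mathrm{length}_g(c)-2\pi\ge\lambda^2\Big(c_2r^{-3}+c_2\varepsilon^{1/2}r^{-2}-C_2\big(r^{-4}+\varepsilon r^{-2}\big)\Big).$$
Fix $r_*>C_2/c_2$. The right side is then positive for small $\lambda$, a contradiction.

***Second case: $r\le r_*$.*** Now $c$ is the graph of a $2\pi$-periodic function $y(t)$ with $|y|+|y'|\lesssim\rho$. The round length element is $D\,dt/(1+y^2)$, where $D^2=1+y^2+y'^2$. The geodesic equation reads
$$y''+y=G,\qquad G=\frac{D^2}{1+f}\Big(f_y-\frac{y'f_t}{1+y^2}\Big)=\partial_yf_1+O(\rho^3\omega+\lambda\varepsilon).$$
In particular $|G|\lesssim\rho$ and $\int|G|\,dt\lesssim\lambda$. So $y^2+y'^2$ is constant up to $O(\rho\lambda)$.

Pass to a subsequence along which $r\to r_\infty$, the vectors $(y(t_j),y'(t_j))/\rho$ converge, and $y(t_j)/\lambda\to Y_j$ modulo $1$. The limiting vectors have norm $r_\infty$. Write $\zeta_\infty=\zeta(r_\infty)$. For $t=t_j+\varepsilon\tau$ we have
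$$\frac{y(t)}\lambda=\frac{y(t_j)}\lambda+\tau\,\frac{y'(t_j)}\rho+O(\varepsilon\tau^2),\qquad\frac{y(t)}\rho=\frac{y(t_j)}\rho+O(\varepsilon|\tau|).$$
Dominated convergence in $\tau$ and (3.3) give
$$\frac1{\lambda^2}\int_cf_1\,ds\to\frac{2\zeta_\infty}{\sqrt3}\sum_{j=0}^2W(Y_j),\qquad\frac G\lambda\,dt\rightharpoonup\frac{2\zeta_\infty}{\sqrt3}\sum_{j=0}^2W'(Y_j)\,\delta_{t_j}, \tag{3.10}$$
the second limit being one of measures on the circle. Also $\lambda^{-2}\int_cf_2\,ds\to b(r_\infty)$.

For each $j$, Green's identity gives
$$y(t_0)+y(t_1)+y(t_2)=\int_{|t-t_j|\le2\pi/3}\sin\Big(\frac{2\pi}3-|t-t_j|\Big)\,G\,dt .$$
Hence $\lambda^{-1}\sum_jy(t_j)$ converges to a number $S$ with $S=\zeta_\infty W'(Y_j)$ for every $j$. We may choose the real representatives $Y_j$ so that $S=\sum Y_j$.

Let $y_0(t)$ describe $c_0$, and put $e=y-y_0$. Then $e''+e=G$ and $\|e\|_{C^1}\lesssim\lambda$. Since $\sum y_0(t_j)=0$, we also have $\sum e(t_j)=\sum y(t_j)$. Expand the round length at its critical point $y_0$, and use (3.10):
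$$T-2\pi=\frac12\int(e'^2-e^2)\,dt+O(\rho^2\lambda^2)=-\frac12\int eG\,dt+o(\lambda^2)=-\frac{\lambda^2S^2}{\sqrt3}+o(\lambda^2).$$
Adding the three contributions and using (3.1) and (3.2), we get
$$\frac{\mathrm{length}_g(c)-2\pi}{\lambda^2}\longrightarrow\frac2{\sqrt3}\Big(\zeta_\infty\sum_jW(Y_j)-\frac{S^2}2\Big)+b(r_\infty)\ \ge\ m(r_\infty)+b(r_\infty)>0 .$$
This is again a contradiction. Thus $\mathrm{sys}(S^2,g)>2\pi$ for small $\lambda$, and Theorem B is proved. ∎

## 4. Remarks and perspectives

1) Some pinching is necessary in the Corollary, because the Calabi–Croke sphere has positively curved smoothings with $\mathfrak S<1/\pi$. The constant $1/4$ is the limit of our tilt estimate. We do not know the optimal constant.

2) The systole is at least twice the injectivity radius. It is therefore natural to ask whether Theorem A holds under the weaker assumptions $K\ge1$ and $\mathrm{sys}\ge\pi$. We have not been able to prove this. Doubled equilateral spherical triangles suggest that the threshold $\pi$ would be optimal, the doubled octant being the limiting case.

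3) The construction of Section 3 gives no curvature bound. We do not know whether the metrics of Theorem B can be chosen with positive curvature.
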